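# Finding $k$ disjoint paths in a directed planar graph in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for each fixed $k$, one can find $k$ vertex-disjoint directed paths with prescribed ends in a planar directed graph in linear time. The algorithm is deterministic and takes time $2^{2^{O(k^2)}}n$. This answers a question raised by Schrijver, and it reduces the polynomial factor in the algorithm of Cygan, Marx, Pilipczuk, and Pilipczuk to $n$.

A solution may be forced to wind around terminals arbitrarily often. We show that this winding can be predicted, up to an error depending only on $k$, by a minimum-cost flow and one sweep through each of at most $4k$ annuli. What remains is a cohomology problem over a free group with potentials of bounded length, which is a 2-satisfiability problem of linear size.

## 1. Introduction

Our subject is the *$k$ disjoint paths problem for directed planar graphs*:

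(1) *given:* a planar directed graph $D=(V,A)$, with *sources* $r_1,\ldots,r_k$ and *sinks* $s_1,\ldots,s_k$;
  *find:* $k$ vertex-disjoint directed paths, the $i$th leading from $r_i$ to $s_i$, or the answer that none exist.

We solve it in time $2^{2^{O(k^2)}}n$, where $n:=|V|+|A|$ (Theorem 1 in Section 7). For each fixed $k$ this is linear.

Without the bound on $k$, or without planarity, the problem is NP-complete (Lynch [11]; Fortune, Hopcroft, and Wyllie [7]). For *undirected* planar graphs and fixed $k$, a linear-time algorithm is due to Reed, Robertson, Schrijver, and Seymour [12]. The bound there is now $2^{O(k^2)}n$ (Cho, Oh, and Oh [3]), and it has been extended to surfaces [4].

For directed planar graphs, Schrijver [13] obtained time $n^{O(k)}$. In [14, Section 1] he raised the possibility of a directed counterpart of [12]. Cygan, Marx, Pilipczuk, and Pilipczuk [5] obtained time $2^{2^{O(k^2)}}n^{O(1)}$. Linear time is known for upward planar graphs [1]. As far as we know, no near-linear bound was known for (1), even for $k=2$.

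Our algorithm draws a tree through the terminals that some solution crosses boundedly often, after cancellation. Given such a tree, (1) becomes a 2-satisfiability problem of linear size. We start from a search tree that is short with respect to changes of arc direction. A solution can cross this tree unboundedly often for two reasons.

The first is spiralling across a part of the tree where all arcs have the same direction. We show that a minimum-cost flow, which ignores the pairing of the terminals, spirals in the same places and equally often, up to a bounded error. The second is winding inside a long annulus. There the paths may run in both directions, so that a flow does not suffice, and we compute the winding by an amortized sweep.

Several ingredients are borrowed. Potentials in a free group and their link with 2-satisfiability are from [13, 14]. Alternating cycles, rings, and the role of spirals are from [5]. Guiding a solution by a tree that follows flow paths through annuli is an idea from the undirected algorithms [10, 3]. Taking maxima and minima of face potentials goes back at least to [9]. The one deep result we use is the irrelevant vertex theorem of [5], stated in Section 4.3. It enters only the analysis.

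## 2. Words and guiding trees

### 2.1. Notation

We may assume that $D$ is weakly connected and embedded in the sphere [8]. By attaching pendant arcs, we may assume that the $2k$ *terminals* $r_i,s_i$ are distinct and have degree one.

Let $\hat D$ be the barycentric subdivision of $D$. Its *nodes* are the vertices, the midpoints of the arcs, and the centres of the faces. Its faces are called *triangles*. A *transversal* is a path in $\hat D$ between two face centres that avoids $V$ and crosses all arcs it meets in the same direction. We orient it so that it passes from the left of each such arc to the right.

A *linkage* consists of $k$ vertex-disjoint directed paths, each from a source to a sink. It determines a *pairing* of sources and sinks. A *solution* is a linkage that pairs each $r_i$ with $s_i$.

Let $G$ be the free group on $g_1,\ldots,g_k$. A *labelling* is a function $\psi:A\to\{1,g_1,\ldots,g_k\}$. It is *proper* if the arcs at $r_i$ and $s_i$ have label $g_i$, and around each other vertex the arcs with label $\ne1$ have a common label and alternately enter and leave. Each solution gives a proper labelling. Conversely, in a proper labelling the arcs labelled $g_i$ contain an $r_i$–$s_i$ path, and these paths form a solution.

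The *word* of a curve avoiding $V$ is the product of the labels of the arcs it crosses, inverted for crossings from right to left. For proper $\psi$, it is invariant under homotopies that fix the ends and avoid the terminals.

Let $\alpha$ be a terminal-free path in $\hat D$. Its *span* is the maximum reduced length of the word of a curve in a thin neighbourhood of $\alpha$. Span does not increase on passing to subpaths, and it is subadditive under concatenation.

### 2.2. From a tree to a solution

**Proposition 1.** *Given a tree $T$ in $\hat D$ whose leaves are the terminals, and $B\ge2$, we can find a solution in time $2^{(kB)^{O(1)}}n$, provided that some proper labelling $\psi$ has span at most $B$ on each terminal-free path in $T$.*

**Proof.** Orient the edges of $\hat D$, giving half-arcs their own direction. For an edge $e$ with triangles $t$ on its left and $t'$ on its right, let $\psi(e)$ be the word of a curve crossing $e$ from $t$ to $t'$.

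The complement of $T$ is a disk without terminals. Fix a triangle $t_0$ touching $T$, and let $f(t)$ be the word of a curve from $t_0$ to $t$ in this disk. Put $\phi(e):=f(t)\psi(e)f(t')^{-1}$. Then:

(2) $\phi(e)=1$ for $e\notin T$; the $\phi$-word around each nonterminal node is $1$; and the $\phi$-word around $r_i$ or $s_i$ is conjugate to the word $g_i^{\pm1}$ that every proper labelling has there.

Walking around $T$ shows that $|f(t)|\le B':=(2k+1)(B+1)$ for each triangle $t$ touching $T$. So $\phi$ is determined by at most $4k$ words of length at most $2B'+1$, one for each maximal unbranched path of $T$.

We try all such $\phi$ satisfying (2). For each, we look for a function $f$ from the triangles to words of length at most $B'$ such that $\psi_f(e):=f(t)^{-1}\phi(e)f(t')$ satisfies:

(3) (i) $\psi_f(e)\in\{1,g_1,\ldots,g_k\}$ if $e$ is a half-arc, and $\psi_f(e)=1$ otherwise;
  (ii) each curve close to a nonterminal vertex has a $\psi_f$-word of length at most 1.

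By (2), any such $f$ gives a proper labelling.

For the right $\phi$ such an $f$ exists. Take the $f$ above and truncate each value to its first $B'$ symbols. This changes nothing at triangles touching $T$. At edges and vertices not in $T$ it preserves (3), since truncation maps each edge of the Cayley tree of $G$ to itself or to a point.

It remains to solve (3). Direct the edges of the Cayley tree from $x$ to $xg_i$. Deleting an edge leaves two *halves*. Introduce a literal for each statement "$f(t)\in H$", where $H$ is a half given by an edge in the ball of radius $B'$. Complementary halves give complementary literals. Add clauses forbidding $f(t)$ to lie in two disjoint halves. The satisfying assignments then correspond to the functions $f$.

Each condition in (3) concerns points $y=w f(t)$, with $w$ a known word of length $O(kB')$. So each statement "$y\in H$" is a literal or a constant. Now:

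- Two points are equal if and only if they lie in the same halves.
- A set $Y$ has diameter at most 1 if and only if it does not meet two disjoint halves given by distinct edges. Using one new variable per half $H$, implied by each statement "$y\in H$", this takes a number of clauses linear in $|Y|$.
- Adjacent points $y,y'$ satisfy $y^{-1}y'\in\{g_1,\ldots,g_k\}$ if and only if $y\in H$ implies $y'\in H$ for each half $H$ containing the head of its edge.

So (3) is a 2-satisfiability problem with $2^{(kB)^{O(1)}}n$ clauses. It is solvable in time linear in its size [2]. ∎

## 3. Annuli and spirals

### 3.1. Height functions

Let $Z$ be a closed annulus without terminals, bounded by an *outer* and an *inner* circuit of $\hat D$. A *strand* across $Z$ is a directed path of $D$ that joins the two boundaries and meets them only in its ends. It may begin or end at the midpoint of an arc. A strand is *inward* or *outward*.

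The universal cover of $Z$ is a strip, which the lift of $D$ cuts into *faces*. Let $\tau$ be the generating translation that moves lifted inward curves to their right.

Given $m\ge1$ disjoint strands, number their lifts consecutively by the integers, so that $\tau$ adds $m$. Their *pattern* is the $m$-periodic sequence $\sigma$, where $\sigma_i\in\{\mathrm{in},\mathrm{out}\}$ is the direction of lift $i$. Their *height function* gives the value $i$ to the faces between lifts $i$ and $i+1$.

More generally, an integer function $q$ on the faces of the strip is *admissible* for $\sigma$ if:

(4) (i) $q(\tau F)=q(F)+m$ for each face $F$;
  (ii) the values around any point differ by at most 1;
  (iii) an arc between values $i-1$ and $i$ has the value $i$ on its right if $\sigma_i=\mathrm{in}$, and on its left if $\sigma_i=\mathrm{out}$.

Conditions (ii) and (iii) are systems of inequalities $q(F')\le u(q(F))$, with $u$ nondecreasing and $u(x+m)=u(x)+m$. So admissibility is preserved by maxima, minima, and adding multiples of $m$.

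The arcs between values $i-1$ and $i$ form *level* $i$. Distinct levels are vertex-disjoint. Around each interior vertex, the arcs of a level alternately enter and leave.

For a path $\alpha$ in $Z$, the *oscillation* $\operatorname{osc}_q(\alpha)$ is the largest difference between values of $q$ on faces touching a fixed lift of $\alpha$. A closed curve is traversed once. For a height function, this is the number of lifted strands that meet the lift of $\alpha$. Clearly:

(5) If, near $\alpha$, the arcs with label $\neq1$ are those in the levels of $q$, and the label depends only on the level, then the span of $\alpha$ is at most $\operatorname{osc}_q(\alpha)$. Equality holds if $\sigma$ is constant.

### 3.2. Loops and spirals

Let $J$ be a transversal and $P$ a linkage. Let a path $S$ of $P$ cross $J$ at $x_0,x_1,\ldots$, in this order along $S$. The *loop* $L_i$ is the simple closed curve $S[x_{i-1},x_i]\cup J[x_{i-1},x_i]$.

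All arcs crossing $J[x_{i-1},x_i]$ enter the same side of $L_i$, called its *inside*. No path of $P$ can leave the inside. So, as in the Poincaré–Bendixson argument, $S$ is outside $L_i$ before $x_{i-1}$ and inside after $x_i$. The part of $J$ beyond $x_i$ is inside, and the opposite end of $J$ is outside. Hence $x_0,x_1,\ldots$ occur in order along $J$, and the insides of the loops decrease.

By reflecting the sphere, which reverses all transversals, we may always assume that $J$ runs from outside to inside. Then the inside of $L_i$ lies to the right of $S[x_{i-1},x_i]$.

Let $m$ be the number of sinks minus the number of sources inside $L_i$. Exactly $m$ paths of $P$ pass from outside to inside, so $1\le m\le k$. One is $S$, and each of the others crosses $J[x_{i-1},x_i]$ once.

For $j\ge i+2$, the *zone* $Z(i,j)$ is the annulus with outer boundary $L_i$ and inner boundary $L_j$. Suppose it contains no terminal. Then its interior meets $P$ in $m$ inward strands. These cross the interior of $J':=J[x_i,x_{j-1}]$, a segment joining the two boundaries, exactly $(j-i-1)m-1$ times.

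Let $\mathcal J$ be a set of transversals, disjoint except for their ends. The *cost* of a linkage is its number of crossings with members of $\mathcal J$. The *marked points* are the terminals and the ends of the members of $\mathcal J$. A *spiral* is a sequence $L_i,\ldots,L_j$ of consecutive loops at some $J\in\mathcal J$ that have the same marked points inside.

### 3.3. Untwisting

**Proposition 2.** *Let $Z=Z(i,j)$ contain no terminal. Let $R_1,\ldots,R_m$ be disjoint inward strands across $Z$ that together cross the interior of $J'$ fewer than $(j-i-6)m$ times. Then $P\cup R_1\cup\cdots\cup R_m$ contains a linkage $P'\ne P$ with the same pairing as $P$. If $L_i,\ldots,L_j$ is a spiral, then $P'$ has smaller cost than $P$.*

**Proof.** Let $p$ be the height function of the strands of $P$, and $q$ that of $R_1,\ldots,R_m$. The difference $p-q$ is invariant under $\tau$. Along either boundary, both functions are monotone and increase by $m$ per turn. So $p-q$ varies by at most $m$ on the faces touching that boundary. Along $J'$ it increases by at least $5m$.

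Hence there is a $v\in m\mathbb Z$ such that $p-q\le v$ at $L_i$ and $p-q\ge v+m$ at $L_j$. The function
$$p':=\max\{\min\{p,\,q+v\},\ p-m\}$$
is admissible. It equals $p$ at $L_i$ and $p-m$ at $L_j$.

So level $l$ of $p'$ meets the boundary only in the outer end of lift $l$ and the inner end of lift $l+m$ of the strands of $P$. As it is balanced at all other vertices, it contains a directed path between these ends. These paths project to $m$ disjoint strands, each having the same ends as a strand of $P$. Substituting them in $P$ gives $P'$.

Extend $\delta:=p-p'$ by $0$ outside $L_i$ and by $m$ inside $L_j$. For any transversal $K$ from $y$ to $z$, the linkage $P'$ crosses $K$ at least $\delta(z)-\delta(y)$ fewer times than $P$ does. Taking $K=J$ shows that $P'\ne P$.

Suppose that we have a spiral and $K\in\mathcal J$. Then $y,z\notin Z$, so $\delta(z)-\delta(y)$ is $m$ times the net number of times that $K$ enters $L_i$. This number is 1 for $K=J$. It is nonnegative for other $K$, which can cross $L_i$ only on $S$, from left to right. So the cost decreases. ∎

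## 4. Layers and rings

### 4.1. Layers

Let $F_0$ be a face of a connected plane directed graph. Put $U_0:=\{F_0\}$. To obtain $U_j$ from $U_{j-1}$, first add all faces that share a vertex with a face in $U_{j-1}$. Then repeatedly add any face that can be reached from the current set by crossing an arc from left to right if $j$ is odd, or from right to left if $j$ is even.

Each face in $U_j\setminus U_{j-1}$ is thus reached from $U_{j-1}$ by a *step*: a passage through a vertex, followed by a possibly trivial transversal within $U_j\setminus U_{j-1}$, traversed in either direction. The steps form a search tree in the barycentric subdivision, and it can be found in linear time.

Each $U_j$ is connected in the dual graph. So, for $j\geq1$ and $F\notin U_j$, the component containing $F$ in the dual graph minus $U_j$ is bounded by a circuit $C_j(F)$. All its arcs have $U_j$ on the same side, so it is a directed cycle. For fixed $F$, these cycles are nested and vertex-disjoint, and they alternate in orientation.

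The tree path from $F_0$ to $F$ meets each $C_j(F)$ in exactly one vertex. No transversal of the tree meets any of the cycles.

### 4.2. Rings and costs

Let $d=2^{O(k^2)}$ be as in Theorem A below, and put
$$h:=100k^2d,\qquad \lambda:=3h .$$
We call a number *small* if it is $h^{O(1)}$. All implicit constants are absolute.

Apply Section 4.1 to $D$, with $F_0$ the face at $r_1$. For each terminal $t$, let $F_t$ be its face and $\rho_t$ the tree path from $F_0$ to $F_t$.

The sets of terminals that the cycles $C_j(F_t)$ separate from $F_0$ form a laminar family, so there are at most $4k$ of them. The cycles belonging to one such set are consecutive. If there are more than $30\lambda+1$, discard the first and rename the others $C_0,\ldots,C_N$. The annulus between $C_0$ and $C_N$ is called a *ring*. Its *core* lies between $C_\lambda$ and $C_{N-\lambda}$, and its *middle* between $C_{10\lambda}$ and $C_{N-10\lambda}$.

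Rings contain no terminals and are pairwise disjoint. The path $\rho_t$ meets a ring only if the ring separates $t$ from $r_1$. Let $\mathcal C$ be the set of all cycles $C_j$ of all rings.

Cut the tree $\bigcup_t\rho_t$ at the ends of the transversals of its steps, at its branch nodes, and at the centres of the $F_t$. It falls into transversals, called *blocks*, and edges incident with vertices of $D$, called *links*. A link has span at most 1 for every proper labelling.

Let $\mathcal J$ be the set of blocks that are not in the middle of a ring. This fixes the cost and the marked points. Each $\rho_t$ has $O(k\lambda)$ steps outside the middles, so the number $\mu$ of marked points is small.

Call a linkage $P$ *cheap* if no linkage with the same pairing has smaller cost. Call it *rigid* if it is the only linkage with its pairing in $P\cup\bigcup\mathcal C$.

**Proposition 3.** *If there is a solution, there is a cheap rigid one. In time $O(kn)$ we can find a cheap rigid linkage, or decide that there is no linkage.*

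**Proof.** Take a cheap solution $P$. Among the solutions in $P\cup\bigcup\mathcal C$, choose $P'$ with the fewest arcs outside $\bigcup\mathcal C$. It is cheap, as no block meets a cycle in $\mathcal C$.

Any solution in $P'\cup\bigcup\mathcal C$ has the same arcs outside $\bigcup\mathcal C$ as $P'$. So it differs from $P'$ by a circulation on the disjoint cycles in $\mathcal C$. This circulation is zero, since neither linkage contains a whole cycle. So $P'$ is rigid.

For the second statement, perform the same two minimizations without prescribing the pairing. Each is a minimum-cost flow problem of value $k$, with unit vertex capacities and costs 0 and 1. Each of the $k$ shortest augmenting paths is found in time $O(n)$ using buckets [6], as all reduced distances are integers between 0 and $n$. ∎

### 4.3. Rigid linkages in a ring

We use the following result of Cygan, Marx, Pilipczuk, and Pilipczuk [5, Theorem 2.2 of the arXiv version].

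**Theorem A.** *There is a $d=2^{O(k^2)}$ with the following property. Let a plane instance of (1) with at most $k$ pairs contain $d$ vertex-disjoint concentric directed cycles of alternating orientation, the outermost of which encloses no terminal. Then deleting a vertex of the innermost cycle does not affect the existence of a solution.*

In this section $P$ is a rigid linkage and $C_0,\ldots,C_N$ are the cycles of a ring.

**Proposition 4.** *$P$ has fewer than $h$ strands across the annulus $Z$ between $C_i$ and $C_{i+h}$.*

**Proof.** Suppose that $S_0,\ldots,S_{h-1}$ are such strands, in cyclic order. Let $H$ be the component of $P\cup\bigcup\mathcal C$ containing them. Choose a vertex $v$ of $S_0$ on $C_{i+h/2}$, and form the layers $U_j$ of $H$ from a face at $v$.

A transversal cannot cross two consecutive cycles both inwards or both outwards, since their orientations differ. So each step advances by at most two cycles. Hence the faces in $U_d$ lie in the interior of $Z$ and do not touch the first $k$ or the last $k$ cycles of $Z$.

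Suppose that no face in $U_d$ touches $S_{h/2}$. Let $F$ be the face of $H$ at a terminal. Then $C_1(F),\ldots,C_d(F)$ lie in the open disk obtained from the interior of $Z$ by deleting $S_{h/2}$. They bound nested disks that contain $v$ and no terminal. As $P$ contains $v$, it meets the innermost one. Theorem A, applied to $H$ with the pairing of $P$, now contradicts rigidity.

So a curve with at most $d$ steps leads from $v$ to $S_{h/2}$ inside $Z$. It meets at least $h/2-1$ other strands, at most $d$ of them in vertices. Hence one of its transversals, $J$, crosses more than $43k^2$ strands.

On each of these strands take the last crossing with $J$. With at most $k$ exceptions, a loop begins there. This loop contains the rest of the strand, so it meets all of the first $k$ cycles of $Z$ or all of the last $k$. Classify the loops by their path, by the set of terminals inside, and by this alternative. There are at most $2k(2k+1)$ classes, so one class has eight loops.

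Thus there are loops $L_l,L_{l'}$, with $l'-l\ge7$ and no terminal between them, that both meet the same $k$ cycles. Each of these cycles contains an inward strand across $Z(l,l')$ that avoids $J$. Proposition 2, applied in $H$, contradicts rigidity. ∎

**Proposition 5.** *A subpath of $P$ that lies in the ring and has both ends on $C_i$ meets neither $C_{i+\lambda}$ nor $C_{i-\lambda}$.*

**Proof.** By symmetry, consider the inner side of $C_i$. A *bend* is a subpath of $P$ in the ring whose ends are on $C_i$ and whose interior is on this side. A bend $\beta$ and a segment of $C_i$, its *base*, bound a disk $\Delta$ in the ring. Suppose that $\beta$ contains a vertex $v$ of $C_{i+j}$, where $j\ge3$. We claim that $\Delta$ contains another bend, which meets $C_{i+j-2}$.

Each of $C_{i+j-1}$ and $C_{i+j-2}$ contains a chord of $\Delta$ separating $v$ from the base. For each cycle take the such chord nearest to the base; it has the base on its outer side. As the orientations are opposite, one of the two chords leads from a vertex of $\beta$ before $v$ to a vertex after $v$.

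By rigidity this chord is not a shortcut, so one of its internal vertices is on $P$. Following $P$ from there in both directions, we reach the base. This proves the claim.

So a bend meeting $C_{i+\lambda}$ yields $h$ nested bends meeting $C_{i+h}$. This contradicts Proposition 4. ∎

**Proposition 6.** *(i) $P$ has fewer than $h$ strands across the ring, and they are disjoint.*

*(ii) Each point of $P$ in the core lies on one of these strands.*

*(iii) Let $p$ be the height function of $m\geq1$ of these strands. Let $\rho$ be a path $\rho_t$ crossing the ring, and $\rho'$ its part in the ring between $C_{j-\lambda}$ and $C_{j+\lambda}$. Then $\operatorname{osc}_p(C_j)\le m+\operatorname{osc}_p(\rho')$, where $C_j$ is traversed from its vertex on $\rho$.*

**Proof.** Parts (i) and (ii) follow directly from Propositions 4 and 5.

For (iii), lift $\rho$ to $\tilde\rho$, and let $\gamma$ be the lift of $C_j$ from $\tilde\rho$ to $\tau\tilde\rho$. Consider a lifted strand meeting $\gamma$, and its subpath between its first and last points over $C_j$. By Proposition 5, this subpath stays between $C_{j-\lambda}$ and $C_{j+\lambda}$.

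Either it meets the lift of $\rho'$ in $\tilde\rho$ or in $\tau\tilde\rho$, or it lies between $\tilde\rho$ and $\tau\tilde\rho$. In the latter case the strand separates the ends of $\gamma$. So the numbers of all such strands lie among $m+\operatorname{osc}_p(\rho')$ consecutive integers. ∎

## 5. Following a minimum-cost flow

### 5.1. Cheap linkages spiral together

**Proposition 7.** *Let $L_i,\ldots,L_j$ be a spiral of a cheap linkage $P$ at $J$, with $j\geq i+2$, and let $P'$ be any linkage.*

*(i) $P'$ crosses $J$ at least $(j-i-6)m$ times in the interior of $Z(i,j)$.*

*(ii) If $j-i\ge8$, each strand of $P'$ across $Z(i,j)$ is inward and crosses $J$.*

**Proof.** There are $m$ more sinks than sources inside the zone's inner boundary. So at least $m$ paths of $P'$ pass from outside $L_i$ to inside $L_j$. They contain disjoint inward strands $R_1,\ldots,R_m$. As $P$ is cheap, Proposition 2 gives (i).

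If $j-i\ge8$, the height function of $R_1,\ldots,R_m$ increases by at least $2m$ along $J'$. So a lift of $J'$ passes across some lifted $R_l$ and its $\tau$-translate.

Any other strand $\beta$ of $P'$ has a lift between these two. So $J'$ crosses $\beta$ in the direction of increasing height. Since $J'$ crosses arcs from left to right, $\beta$ is inward. The same argument applies to the $R_l$ themselves. ∎

**Proposition 8.** *There is a small number $b\geq k$ such that the numbers of crossings of two cheap linkages with any segment $K$ of a block $J\in\mathcal J$ differ by at most $b$.*

**Proof.** Let $P,P'$ be cheap. Call a crossing $x_l$ of a path of $P$ with $J$ *special* if it is the first or the last, or if $L_l$ and $L_{l+1}$ have different marked points inside. There are $O(k\mu)$ special crossings. Deleting them cuts $K$ into $O(k\mu)$ intervals.

Let such an interval contain precisely the crossings $x_i,\ldots,x_j$ of some path. Then $L_i,\ldots,L_{j+1}$ is a spiral, and $P$ crosses the interval at most $(j-i+2)m$ times. By Proposition 7(i), $P'$ crosses it at least $(j-i-5)m$ times.

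Summing over the intervals, $P$ crosses $K$ at most $O(k^2\mu)$ more often than $P'$. The reverse bound follows by symmetry. ∎

### 5.2. Coils and detours

From now on, $Q$ is the linkage computed in Proposition 3. Moreover, $\psi$ is a cheap rigid solution, which we identify with its labelling. The algorithm knows $Q$ but not $\psi$.

Call a maximal spiral $L_i,\ldots,L_j$ of $Q$ *long* if $j-i>b+h+41$. If $S$ is its path, then $S[x_{i+20},x_{j-20}]$ is its *coil*.

**Proposition 9.** *Each coil has small span with respect to $\psi$. Each of the loops $L_{i+20},\ldots,L_{j-20}$ meets fewer than $2k$ cycles of $\mathcal C$.*

**Proof.** Put $Z:=Z(i,j)$. By Proposition 7(ii), a subpath of $\psi$ in $Z$ cannot go from a loop $L_l$ back to $L_{l-8}$. So every point of $\psi$ between $L_{i+8}$ and $L_{j-8}$ lies on a strand across $Z$, and all these strands are inward. Hence they are disjoint, and there are $m$ of them. Let $p$ be their height function, and let $q$ be that of the strands of $Q$.

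Lift the coil to $\tilde\alpha$, and let $\tilde x_l$ be its point over $x_l$. The function $q$ has oscillation 1 on $\tilde\alpha$. By Proposition 8, $p-q$ varies by $O(b)$ along $J[x_{i+20},x_{j-20}]$. As $p-q$ is $\tau$-invariant, the values of $p$ at the points $\tilde x_l$ differ by $O(b)$.

Now let a lifted strand of $\psi$ meet $\tilde\alpha$ between $\tilde x_{l-1}$ and $\tilde x_l$, and follow it forwards. By Proposition 7(ii), it crosses $J$ before reaching $L_{l+8}$, and it does not go back to $L_{l-8}$. So it meets the lift of $J'$ through $\tilde x_{l-1}$ or through $\tilde x_l$, somewhere between $L_{l-8}$ and $L_{l+8}$.

This part of $J$ is crossed $O(k)$ times by $Q$, and hence $O(b)$ times by $\psi$. So the number of the strand is within $O(b)$ of the values of $p$ at the $\tilde x_l$. Thus $p$ has oscillation $O(b)$ on the coil, and (5) bounds the span.

Finally, let $C\in\mathcal C$ meet one of the stated loops $L_l$. It cannot lie in $Z(l-7,l+7)$: since $C$ separates terminals, it would go around this zone and meet $J$. So $C$ contains an inward strand across $Z(l-7,l)$ or $Z(l,l+7)$ that avoids $J$. As $Q$ is cheap, Proposition 2 allows fewer than $k$ such cycles for each of the two zones. ∎

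A *piece* of a block $J\in\mathcal J$ is either a subpath of a coil at $J$, or a segment of $J$ with no point of such a coil in its interior. Each path of $Q$ has at most $\mu+1$ maximal spirals at $J$. So only a small number of crossings of $Q$ with $J$ are not on coils at $J$. Propositions 8 and 9 give:

(6) Each piece has small span with respect to $\psi$. A piece that is a segment of $J$ is crossed a small number of times by $Q$ and by $\psi$. Each point of a piece is separated from $J$ by fewer than $2k$ cycles of $\mathcal C$.

The *detour* of $J$ is the following walk between its ends. Go along $J$. On arriving at a point of a coil at $J$, follow that coil to its farthest point on $J$, and then continue along $J$. Each coil is used at most once, so the detour consists of a small number of pieces.

For each block and each path of $Q$, one search of $\hat D$ finds the regions between consecutive loops, and hence the spirals. So all detours can be computed in time $h^{O(1)}n$.

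## 6. Crossing a ring

Fix a ring, with cycles $C_0,\ldots,C_N$, and a path $\rho=\rho_t$ crossing it. Let $m<h$ be the number of strands of $\psi$ across the ring. If $m\ge1$, let $\sigma$ be their pattern and $p$ their height function.

The ring is *empty* if $m=0$, *one-way* if $\sigma$ is constant, and *two-way* otherwise. In this section the algorithm is given $m$ and $\sigma$.

### 6.1. A reference function

For a nonempty ring we compute an admissible function $q$ for $\sigma$.

In a one-way ring, counting the sources and sinks inside $C_N$ shows that $Q$ has at least $m$ strands in the same direction as those of $\psi$. Let $q$ be the height function of $m$ of them.

In a two-way ring, an admissible function can rise along a transversal only through levels with $\sigma_i=\mathrm{in}$. It can fall only through levels with $\sigma_i=\mathrm{out}$. Hence:

(7) In a two-way ring, each admissible function is monotone along each transversal, with oscillation less than $m$.

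**Proposition 10.** *In a two-way ring we can find, in time $h^{O(1)}n$, an admissible function $q$ that has small oscillation on each $C_j$.*

**Proof.** Let $W_j$ be the annulus between $C_{j-1}$ and $C_j$. For each face and each vertex in the ring, fix a lift meeting the region between $\tilde\rho$ and $\tau\tilde\rho$, and introduce an integer variable. The values at the other lifts follow from (4)(i).

We express (4)(ii) by $q(v)\le q(F)\le q(v)+1$ for each lifted vertex $v$ and each face $F$ around it. Let $X_j$ be the set of variables of the faces and vertices that belong to $W_j$ and not to $W_{j-1}$. Choose $z_j\in X_j$. To (4) we add the constraints
$$|q(z)-q(z_j)|\le\beta\qquad(z\in X_j\cup X_{j+1}),$$
where $\beta$ is a suitable small number.

For $\beta$ large enough, $p$ satisfies these constraints, if each vertex gets the least value around it. Indeed, by (7) and Proposition 6(iii), $p$ has oscillation $O(\lambda m)$ on each $C_j$. Cutting $W_j$ along $\rho$ gives a disk, and each lifted strand meeting a lift of this disk meets its boundary. So $p$ varies by $O(\lambda m)$ on it.

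Conversely, any solution of the constraints is a function as required.

There are $O(n)$ constraints. Each has the form $y\le u(x)$, with $u$ nondecreasing and $u(x+m)=u(x)+m$, and each lies within two consecutive sets $X_j$. Let $q_j$ be the greatest solution of the constraints within $X_1\cup\cdots\cup X_j$ that has $q_j(z_1)\le0$.

We compute $q_1,\ldots,q_N$ in turn. Initially $z_1$ has value 0, and the other variables in $X_1$ have value $\beta$. To pass from $q_j$ to $q_{j+1}$, give the variables in $X_{j+1}$ the value $q_j(z_j)+\beta$. At each stage, as long as some constraint $y\le u(x)$ is violated, lower $y$ to $u(x)$. The values never fall below the greatest solution, so they end at it.

We claim that
$$q_N(z_j)\ge q_j(z_j)-2\beta-m .$$
Let $c\in m\mathbb Z$ be largest such that $q_N+c\le q_j$ on $X_j$. Then $q_N(z_j)+c\ge q_j(z_j)-2\beta-m$. Define $q':=\min\{q_j,q_N+c\}$ on $X_1,\ldots,X_j$, and $q':=q_N+c$ on $X_j,\ldots,X_N$. The two definitions agree on $X_j$. So $q'$ satisfies all constraints, and $q'(z_1)\le0$. Hence $q_N\ge q'$, which proves the claim.

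It follows that no variable ever drops by more than $4\beta+m$ below its initial value; for $X_1$, use $q_N(z_1)>-m$. After each drop we re-examine only the constraints containing that variable. So the total time is $O((\beta+m)n)$. ∎

If the algorithm is given a wrong pattern, it stops as soon as a variable drops too far.

### 6.2. Bridges

**Proposition 11.** *Let $\rho_t$ cross the ring. In time $h^{O(1)}n$ we can find a walk joining the vertices of $\rho_t$ on $C_{10\lambda}$ and $C_{N-10\lambda}$, lying between $C_{9\lambda}$ and $C_{N-9\lambda}$, and consisting of a small number of paths in $\hat D$. If the ring is empty, these paths avoid $\psi$. Otherwise $q$ has small oscillation on each of them.*

We call this walk a *bridge*.

**Proof.** In an empty ring take $\rho_t$ itself, using Proposition 6(ii).

In a two-way ring, level 0 of $q$ separates the two ends of the strip. So it contains an undirected path across the middle. This path projects injectively, and $q$ has oscillation 1 on it. Join its ends to $\rho_t$ along $C_{10\lambda}$ and $C_{N-10\lambda}$.

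In a one-way ring, take on each of the $m$ chosen strands of $Q$ the shortest subpath containing all its vertices on $C_{10\lambda}\cup C_{N-10\lambda}$. By Proposition 5, it lies between $C_{9\lambda}$ and $C_{N-9\lambda}$.

From each of the two given vertices, follow its cycle until a chosen strand is first met. Moreover, any two cyclically consecutive chosen strands are joined by a segment of $C_{10\lambda}$ that has no other contact with the chosen strands. Together these give a walk of $O(m)$ paths, each with oscillation at most 2. ∎

### 6.3. Adjusting the solution

**Proposition 12.** *Let the ring be nonempty.*

*(i) Any piece that meets the annulus between $C_{3\lambda}$ and $C_{N-3\lambda}$ lies in the core, and $p$ and $q$ have small oscillation on it.*

*(ii) Between $C_{3\lambda}$ and $C_{7\lambda}$ there is a simple closed curve $\gamma_1$ around the ring on which $p$ and $q$ have small oscillation. There is such a curve $\gamma_2$ between $C_{N-7\lambda}$ and $C_{N-3\lambda}$.*

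**Proof.** (i) By (6), and as $4k<\lambda$, the piece and its block $J$ lie in the core. There $\psi$ and $Q$ consist only of their strands across the ring.

In a two-way ring, $\psi$ crosses $J$ fewer than $h$ times, by (7). So $Q$ crosses $J$ fewer than $h+b$ times, and there is no coil at $J$. Hence the piece is part of $J$, and (7) applies.

In a one-way ring, the oscillation of $p$ equals the span, by (5), and so is small. A subpath of a coil lies on one strand of $Q$, so $q$ has oscillation at most 1 on it. For a segment of $J$, use (6).

(ii) By symmetry, consider $\gamma_1$. In a two-way ring take $C_{5\lambda}$.

In a one-way ring, consider the blocks of $\rho$ between $C_{4\lambda}$ and $C_{6\lambda}$. They belong to $\mathcal J$. If none has a coil, each is crossed a small number of times by $Q$ and by $\psi$. Then $C_{5\lambda}$ works, by Proposition 6(iii).

Otherwise, let $\gamma_1$ be a loop at one of these blocks whose part on $Q$ lies in a coil. By Proposition 9 it lies between $C_{3\lambda}$ and $C_{7\lambda}$. It separates terminals, so it goes around the ring. Its part on $Q$ is covered by (i). Its part on the block is crossed at most $k+1$ times by $Q$, and at most $k+1+b$ times by $\psi$. ∎

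**Proposition 13.** *There is a proper labelling $\psi^*$ that has small span on all pieces and on all paths making up the bridges.*

**Proof.** We modify $\psi$ in each nonempty ring separately. By Proposition 12(ii), the values of $p-q$ on the faces touching $\gamma_i$ lie in an interval $I_i$ of small length with ends in $m\mathbb Z$, for $i=1,2$.

Let $g$ be the continuous function with $g(0)=0$ that has slope 1 on $I_1\cup I_2$ and slope 0 elsewhere. Its range has small length, and $g(x)=x+c_i$ on $I_i$ for some $c_i\in m\mathbb Z$. Up to adding a multiple of $m$, it is a composition of maps of the forms
$$\min\{x,v\},\qquad\max\{x,v\},\qquad\max\{\min\{x,v\},x-w\}\qquad(v,w\in m\mathbb Z).$$
So $q+g(p-q)$ is admissible. Define
$$p^*:=\begin{cases}p+c_1&\text{between }C_0\text{ and }\gamma_1,\\ q+g(p-q)&\text{between }\gamma_1\text{ and }\gamma_2,\\ p+c_2&\text{between }\gamma_2\text{ and }C_N.\end{cases}$$
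The formulas agree on the faces touching $\gamma_1$ or $\gamma_2$. So $p^*$ is admissible.

In the core, give each arc in level $l$ of $p^*$ the label of lift $l$ of the strands of $\psi$. Give all other arcs in the core label 1. Since $c_1,c_2\in m\mathbb Z$, and by Proposition 6(ii), labels change only between $\gamma_1$ and $\gamma_2$. By (4), the resulting labelling $\psi^*$ is proper.

A bridge in a nonempty ring lies between $\gamma_1$ and $\gamma_2$, where $p^*-q$ has small range. So Proposition 11 and (5) bound the span of its paths. In an empty ring the span is 0.

A piece that does not meet any of the modified regions keeps its span. Any other piece is covered by Proposition 12(i), and meets at most one of $\gamma_1,\gamma_2$. Each of the three formulas for $p^*$ is nondecreasing in $p$ and in $q$, and commutes with adding the same constant to both. So the oscillation of $p^*$ on the piece is at most twice the larger of those of $p$ and $q$. Now apply (5). ∎

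## 7. The algorithm

**Theorem 1.** *Problem (1) can be solved deterministically in time $2^{2^{O(k^2)}}n$. In particular, it is solvable in linear time for each fixed $k$.*

**Proof.** Compute the layers, the rings, the blocks, the linkage $Q$, and the detours. If there is no linkage, there is no solution.

Next try all choices of $m<h$ and $\sigma$ for the at most $4k$ rings. There are $2^{O(kh)}$ choices. For each, compute the reference functions and the bridges, abandoning the choice if this fails.

In each $\rho_t$, replace every block in $\mathcal J$ by its detour, and every passage through the middle of a ring by a bridge. This gives a terminal-free walk from the centre of $F_0$ to the centre of $F_t$. It consists of a small number of paths in $\hat D$.

Turn this walk into a path as follows. Omit constituent paths until nonconsecutive ones are disjoint. Then follow each remaining one only until it first meets the next.

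Starting from the centre of $F_0$, add the resulting paths one by one, each from the centre of $F_t$ until it first meets the part already built. Finally join each terminal to the centre of its face. We obtain a tree $T$ whose leaves are the terminals. Each terminal-free path in $T$ consists of a small number of subpaths of links, pieces, and paths of bridges.

Apply Proposition 1 to $T$, with a sufficiently large $B=h^{O(1)}$. Any output is a solution.

Suppose that a solution exists. By Proposition 3 there is a cheap rigid one, $\psi$. By Proposition 6(i), one of our choices gives its patterns in all rings. For that choice, the labelling $\psi^*$ of Proposition 13 has span at most $B$ on each terminal-free path in $T$. So a solution is found.

The total time is $2^{h^{O(1)}}n$, and $h=2^{O(k^2)}$. ∎

## 8. Further questions

The second exponential in Theorem 1 comes from enumerating all patterns and all words of small length. We do not know whether linear time can be combined with a factor $2^{k^{O(1)}}$, as in the undirected case [3].

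Schrijver's polynomial-time algorithm extends to each fixed orientable surface [14]. Our proof uses the sphere in Theorem A and in the fact that every loop separates. We have not been able to extend the linear bound to other surfaces.
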